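\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\HZ}{\mathbf{H}\Z}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\SHS}{\mathcal{SH}^{S^1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Be}{\operatorname{Be}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\et}{\text{\'et}}

\newtheorem{theorem}{Theorem}[section]
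\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Hopf invariant one for motivic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42 (primary), 55P45, 55Q25 (secondary)}
\keywords{Motivic homotopy theory, Hopf invariant, $H$-space, suspension theorem}

\begin{abstract}
We solve the Hopf invariant one problem for motivic spheres over algebraically closed fields of characteristic zero.
Exactly eleven spheres admit a unital multiplication: the seven classical ones and $S^{3,1}$, $S^{7,1}$, $S^{7,2}$, $S^{7,3}$.
Over a general field of characteristic zero we find the arithmetic conditions under which the four new multiplications exist, leaving undecided only $S^{7,2}$ over certain fields of level two.
As applications we decide when the corresponding stable Hopf elements exist, and split Milnor-Witt $K$-theory off some unstable homotopy sheaves of spheres.
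\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Adams proved that the only spheres with a unital multiplication are $S^0$, $S^1$, $S^3$ and $S^7$ \cite{Adams}.
Motivic homotopy theory has a two-parameter family of spheres $S^{a,b}=S^{a-b}\wedge\Gm^{\wedge b}$, and the same question can be asked of them over each base field.
Seven of them are $H$-spaces for visible reasons.
These are the constant spheres $S^{0,0}$, $S^{1,0}$, $S^{3,0}$, $S^{7,0}$, the groups $\Gm=S^{1,1}$ and $SL_2\simeq S^{3,2}$, and the split octonions of norm one, which form a model of $S^{7,4}$.
We call these seven spheres \emph{classical}.

The aim of this paper is to find the others, and the answer depends on the field.
Theorem~\ref{thm:main} says that over a field $F$ of characteristic zero only four more spheres can occur, under the following conditions.
\begin{center}
\small
\begin{tabular}{l|l}
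$S^{3,1}$ & if and only if $\zeta_8\in F$\\
$S^{7,1}$, $S^{7,3}$ & if and only if $\zeta_{16}\in F$\\
$S^{7,2}$ & only if $\sqrt2\in F$ and $-1$ is a sum of two squares in $F$;\\
 & if $\sqrt2\in F$ and $F$ contains a totally imaginary number field
\end{tabular}
\end{center}
The classification is thus complete over fields containing $\sqrt{-1}$, number fields, $p$-adic fields and formally real fields.
One case escapes us.
We do not decide $S^{7,2}$ over fields of level two which contain $\sqrt2$ but no totally imaginary number field, such as the function field of $x^2+y^2=-1$ over $\Q(\sqrt2)$.
We do not treat positive characteristic.

The new multiplications have no evident geometric source, since none of the four spheres is equivalent to a smooth scheme \cite{ADF}.
They amount to maps $S^{2a+1,2b}\to S^{a+1,b}$ of Hopf invariant one, whose stable classes deserve the names $\tau\nu$, $\tau^3\sigma$, $\tau^2\sigma$ and $\tau\sigma$.
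However, $\tau$ is a map of spheres only after completion, and only in the presence of all $2$-power roots of unity.
Even where the stable classes exist, they lie outside the range in which the $\PP^1$-suspension theorem of Asok, Bachmann and Hopkins \cite{ABH} desuspends them.
For $b=1$ that theorem does not apply to the target at all.

Our argument has parallels with the method by which Kylling and Wilson \cite{KW} control the motivic Adams spectral sequence over a general field.
They observe that Steenrod operations are linear over $k_*=K^M_*(F)/2$ and are induced from those over $\R$.
This gives an extension
\begin{equation}\label{eq:KW}
0\to \Ext^s_\R\otimes_{\Z/2[\rho]}k_*\to \Ext^s_F\to \Tor_1^{\Z/2[\rho]}(\Ext^{s+1}_\R,k_*)\to 0 .
\end{equation}
A vanishing region for the universal $\Ext$-groups then persists over $F$, shifted by the virtual cohomological dimension.
Both parts of this method have a counterpart here.
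The $\Tor$-term is where $\tau^2\sigma$ has to be detected, and this corresponds to the condition on the level.
Vanishing regions shifted by the cohomological dimension are what we use to construct maps, although we obtain them from the slice filtration instead of the Adams filtration.

The most useful of these regions concerns the fiber of $\PP^1$-stabilization.
This fiber is twice as effective as the spectrum one starts with, and it is invisible in topology.
We deduce in Theorem~\ref{thm:susp} that, over a field of cohomological dimension $d$, stabilization of a $q$-effective $S^1$-spectrum is an isomorphism mod $2$ in weights at most $2q-d$, with no restriction on the stem.
For a sphere of weight $b$ over a number field this misses the weight $2b$ that we need by two.
We recover the loss by factoring the Hopf map through a Kahn-Priddy transfer, whose source is $(b+1)$-effective.
What remains is to split off the top cell of a motivic form of $\RP^3$ or $\RP^7$.
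That is a question about Galois actions, and it can be answered over the $2$-integers of a cyclotomic field.

\subsection*{Previous work}
Dugger and Isaksen \cite{DI13} studied the Hopf elements which come from split composition algebras.
The closest work to ours is that of Balderrama, Culver and Quigley \cite{BCQ}.
They take up the Hopf invariant one problem over general fields, relate it to the $1$-line of the motivic Adams spectral sequence, and solve it for spheres which have a smooth model.
We claim no novelty for the bound on the weight in Lemma~\ref{lem:weight}, or for the formally real case of the classification.
To our knowledge no nonclassical motivic sphere was known to be an $H$-space over any field.

Levine \cite{Lev14} compared motivic and classical stable homotopy in weight zero over algebraically closed fields.
Bachmann, Elmanto and {\O}stv{\ae}r \cite{BEO} extended his convergence theorem for the slice tower, and Bachmann and {\O}stv{\ae}r \cite{BO} announced a Quillen-Lichtenbaum property for the sphere.
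The two lemmas of Section~\ref{sec:etale} are of this kind and follow Levine's argument.
Gant and Williams \cite{GW} have combined stable comparison results with \cite{ABH} to study unstable homotopy groups within the range of that suspension theorem.
The passage from the top cell of a projective space to a Hopf map is classical \cite{KP}.
The idea of computing over rings of $2$-integers with a simple \'etale homotopy type is due to Dwyer and Friedlander \cite{DF}, and was brought to motivic spectra in \cite{BO}.

\subsection*{Organization of this paper}
Section~\ref{sec:rec} states the results we quote.
The necessary conditions are derived in Section~\ref{sec:obs}.
In Section~\ref{sec:etale} we compare motivic and \'etale homotopy groups, and in Section~\ref{sec:detour} we use the comparison to prove the suspension theorem.
The projective spaces and the transfer are constructed in Section~\ref{sec:proj}, and their top cells are split off in Section~\ref{sec:split}.
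Section~\ref{sec:main} assembles the classification.
Two applications follow in Section~\ref{sec:app}.

\subsection*{Notation}
All fields have characteristic zero.
An $H$-space is a pointed motivic space $Y$ with a map $Y\times Y\to Y$ which extends the fold map of $Y\vee Y$ up to homotopy.
\begin{center}
\footnotesize
\begin{tabular}{l|l}
$S^{a,b}$, $T$ & $S^{a-b}\wedge\Gm^{\wedge b}$, the sphere $\A^1/\Gm\simeq S^{2,1}$\\
$\SHS(k)$, $\SH(k)$ & motivic $S^1$-spectra, motivic $\PP^1$-spectra\\
$\sigma^\infty$, $\omega^\infty$ & stabilization $\SHS(k)\to\SH(k)$, its right adjoint\\
$\Sph$, $\HZ$ & sphere spectrum, motivic cohomology spectrum\\
$\pi_{s,w}(E)$ & $[S^{s,w},E]$, with $w\ge0$ for $S^1$-spectra\\
$f_j$, $s_j$ & effective covers, slices\\
$\Be$, $L$ & Betti realization, $2$-adic \'etale realization\\
$H^{*,*}$, $\tau$, $\rho$ & mod $2$ motivic cohomology, the classes of $-1$ in $H^{0,1}$ and $H^{1,1}$\\
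$\chi$, $\zeta_m$ & $2$-adic cyclotomic character, a primitive $m$-th root of unity\\
$\cd_2(k)$ & $2$-cohomological dimension\\
level of $F$ & least number of squares in $F$ with sum $-1$
\end{tabular}
\end{center}

\section{Recollections on motivic spheres, effective spectra and realization functors}\label{sec:rec}
This section lists the results from the literature on which the proofs rest.

\subsection*{Motivic spaces}
\begin{itemize}
\item[(M1)] For $a-b\ge2$ and $b\ge1$ the endomorphism ring of $S^{a,b}$ is $GW(k)$, both unstably and in $\SHS(k)$ \cite[Corollary 6.43]{Morel}.
For $k\subset\C$ the degree of the Betti realization is the rank.
If $k$ is not formally real, the elements of rank zero are nilpotent.
\item[(M2)] If $X$ is $n$-connected with $n\ge1$, every map $S^{i+j,j}\to X$ in $\SHS(k)$ with $i\le 2n+1$ comes from a map of spaces \cite[Theorem 6.61]{Morel}.
\item[(M3)] For connected $Y$ the James construction $JY$ is a model of $\Omega\Sigma Y$.
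If $Y$ is $(n-1)$-connected with $n\ge2$, the inclusion of the second stage $J_2Y$ is surjective on $[S^{i+j,j},-]$ for $i\le 3n-2$.
A map of simply connected motivic spaces with contractible cofiber is an equivalence.
See \cite{WW,AWW}.
\item[(M4)] Let $O(S^{p,q})$ be the smallest class of pointed motivic spaces which contains $S^{p,q}\wedge U_+$ for all smooth $U$ and is closed under colimits and cofiber extensions.
If $X\in O(S^{p,q})$ with $p-q\ge2$ and $q\ge2$, then the fiber of $X\to\Omega^{2,1}\Sigma^{2,1}X$ lies in $O(S^{c,2q})$, where $c=\min(2p-1,p+2q-1)$ \cite[Theorem 1]{ABH}.
\end{itemize}

\subsection*{Effective spectra}
In either $\SHS(k)$ or $\SH(k)$, let $\cC(n,q)$ be the subcategory generated under colimits and extensions by the objects $S^{n+q,q}\wedge U_+$ with $U$ smooth.
\begin{itemize}
\item[(E1)] $\cC(n,q)$ consists of the $q$-effective objects which are $n$-connective in the homotopy $t$-structure.
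In particular $\pi_{s,w}$ vanishes on it for $s-w<n$.
The functors $f_j$ preserve connectivity, and in $\SHS(k)$ the functor $\Omega^{1,1}$ maps $\cC(n,q+1)$ to $\cC(n,q)$.
See \cite[Theorem 7.4.2]{Lev08}, \cite[\S6]{BY} and \cite{Bac17}.
\item[(E2)] Slices in $\SH(k)$ are $\HZ$-modules.
We have $s_0\Sph=\HZ$, and for $t>0$ the slice $s_t\Sph$ is a finite sum of spectra $\Sigma^{m,t}\mathbf{H}A$ with $A$ finite and $m<2t$ \cite[\S2]{RSO}.
\item[(E3)] If $\cd_2(k)<\infty$ and $E\in\SH(k)$ is bounded below, then $\lim_j f_j(E)/2$ has trivial bigraded homotopy groups \cite[\S5]{BEO}.
The result is stated there modulo a power of $[-1]$, which is nilpotent because $k$ is not formally real.
\item[(E4)] If $E\in\SH(\C)$ is killed by a power of $2$, then $E$ has the same cohomology on the henselization of a smooth variety at a closed point as on that point \cite{HY,AD}.
\end{itemize}

\subsection*{Realization functors}
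For a scheme $B$ over $\Z[1/2]$, the $2$-completed \'etale localization of $\SH(B)$ is the category of $2$-complete hypersheaves of spectra on the small \'etale site \cite{Bac21,BH}.
We write $L$ for the resulting functor on $\SH(B)$.
It is symmetric monoidal, preserves colimits and commutes with base change.
On $\HZ/2$ it induces the usual map from motivic to \'etale cohomology.

Betti realization has \'etale hyperdescent \cite{DI04} and is left inverse to the constant functor.
Hence the stalk of $LE$ at a complex point is the $2$-completion of $\Be(E)$, and at a real point the Galois group acts by complex conjugation.
The Galois action on the stalk of $LS^{a,b}$ has degree $\chi^b$.

Let $k\subset\C$ have $\cd_2(k)=d<\infty$, and put $\pi^{\et}_{s,w}(E)=[LS^{s,w},LE]$.
The descent spectral sequence shows that $\pi^{\et}_{s,w}(E/2)$ commutes with sums in $E$, and that
\begin{equation}\label{eq:etconn}
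\pi^{\et}_{s,w}(E/2)=0\quad\text{for } E\in\cC(n,q)\text{ and } s<n+q-d .
\end{equation}

\subsection*{The prime 2}
By Voevodsky's theorem \cite{V03b}, $\Z/2(j)$ is the truncation $\tau_{\le j}$ of the \'etale pushforward of $\Z/2$.
Thus $H^{*,*}(F)=k_*[\tau]$.
Moreover $H^{i,j}(U)\to H^i_{\et}(U;\Z/2)$ is an isomorphism for all $i$ when $U$ is smooth over $k$ and $j\ge\dim U+\cd_2(k)$.

The Steenrod squares are compatible with Betti realization.
Their action on $H^{*,*}(F)$ is $k_*$-linear and is induced from the action over $\R$ \cite[\S2]{KW}.
We need the formula $\Sq^2(\tau^2)=\rho^2\tau$ and two Adem relations \cite{V03a,Riou}:
\begin{equation}\label{eq:adem}
\Sq^2\Sq^8=\Sq^{10}+\tau\Sq^9\Sq^1,\qquad \Sq^4\Sq^6=\Sq^{10}+\Sq^8\Sq^2 .
\end{equation}

\section{Obstructions at the prime 2}\label{sec:obs}
Here we derive the necessary conditions, all of which are stable.
Let $F\subset\C$, $a\ge1$ and $b\ge0$.
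We call $\alpha\in\pi_{a,b}(\Sph)$ a \emph{Hopf element} if $\Be(\alpha)$ is detected by $\Sq^{a+1}$.

\begin{lemma}\label{lem:weight}
Let $\alpha\in\pi_{a,b}(\Sph)$ be a Hopf element.
Then $a\in\{1,3,7\}$ and $2b\le a+1$.
The cohomology of the cone of $\alpha$ is free over $H^{*,*}(F)$ on classes $x\in H^{0,0}$ and $y\in H^{a+1,b}$, and
\[
\Sq^ix=0\quad(0<i\le a),\qquad \Sq^{a+1}x=\tau^{(a+1)/2-b}\,y .
\]
\end{lemma}
\begin{proof}
The restriction on $a$ is Adams's theorem.
Since $H^{-a,-b}(F)=0$, the cohomology is free on $x$ and $y$.
For $i>0$ we have $H^{i,\lfloor i/2\rfloor}(F)=0$.
Therefore $\Sq^ix=c_iy$ with $c_i\in H^{i-a-1,\lfloor i/2\rfloor-b}(F)$, and this group is zero for $i\le a$.
Betti realization shows that $c_{a+1}\ne0$.
So its weight is nonnegative and it is a power of $\tau$.
\end{proof}

\begin{lemma}\label{lem:level}
If there is a Hopf element in $\pi_{7,2}(\Sph)$, then $-1$ is a sum of two squares in $F$.
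\end{lemma}
\begin{proof}
By Lemma~\ref{lem:weight}, the second relation in \eqref{eq:adem} gives $\Sq^{10}x=0$.
The first relation then gives $\Sq^2\Sq^8x=0$.
The class $y$ is pulled back from a sphere, so
\[
0=\Sq^2(\tau^2y)=\Sq^2(\tau^2)\,y=\rho^2\tau y .
\]
Hence $\rho^2=0$ in $k_2$.
This means that the quaternion algebra $(-1,-1)$ splits over $F$.
\end{proof}

\begin{remark}
Over $\R$ the same computation is the $\rho$-Bockstein differential from $\tau^2h_3$ to $\rho^2\tau h_1h_3$.
So $\tau^2h_3$ does not come from the left-hand term of \eqref{eq:KW}.
It appears through the $\Tor$-term when $\rho^2=0$ in $k_*$.
\end{remark}

\begin{lemma}\label{lem:galois}
If there is a Hopf element in $\pi_{a,b}(\Sph)$, then $\chi^b\equiv1$ on the Galois group of $F$, modulo $8$ if $a=3$ and modulo $16$ if $a=7$.
\end{lemma}
\begin{proof}
The stalk of $L\alpha$ commutes with the Galois action up to homotopy.
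Thus $\chi(\gamma)^b\Be(\alpha)=\Be(\alpha)$ in the $2$-primary stable stem for every $\gamma$.
There $\Be(\alpha)$ is an odd multiple of $\nu$ or $\sigma$, which have orders $8$ and $16$.
\end{proof}

\begin{proposition}\label{prop:nec}
Suppose a nonclassical sphere $S^{a,b}$ is an $H$-space over a field $F$.
Then one of the following holds.
\begin{enumerate}
\item $(a,b)=(3,1)$ and $\zeta_8\in F$.
\item $(a,b)$ is $(7,1)$ or $(7,3)$, and $\zeta_{16}\in F$.
\item $(a,b)=(7,2)$, $\sqrt2\in F$, and $-1$ is a sum of two squares in $F$.
\end{enumerate}
\end{proposition}
\begin{proof}
By continuity the multiplication is defined over a finitely generated subfield, so we may assume $F\subset\C$.
The Hopf construction is a map $S^{2a+1,2b}\to S^{a+1,b}$ whose realization has Hopf invariant $\pm1$.
Its stable class is a Hopf element.
By Lemma~\ref{lem:weight}, $(a,b)$ is one of the four listed pairs.

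Now apply Lemma~\ref{lem:galois}.
For odd $b$, the congruence for $\chi^b$ is equivalent to the same congruence for $\chi$.
For $b=2$, the condition $\chi^2\equiv1\bmod16$ means $\chi\equiv\pm1\bmod 8$, that is, $\sqrt2\in F$.
The condition on the level is Lemma~\ref{lem:level}.
\end{proof}

\section{Comparison with \'etale homotopy}\label{sec:etale}
In this section $k\subset\C$ is a field with $\cd_2(k)=d<\infty$.
We find two regions in which motivic and \'etale homotopy groups agree.
For $E\in\SH(k)$ let $D_{s,w}(E)$ be the relative groups in the exact sequence
\[
\cdots\to\pi_{s,w}(E)\to\pi^{\et}_{s,w}(E)\to D_{s,w}(E)\to\pi_{s-1,w}(E)\to\cdots .
\]
A cofiber sequence of spectra induces a long exact sequence of these groups.

\begin{lemma}\label{lem:QL}
If $E\in\SH(k)$ lies in $\cC(n,q)$, then $D_{*,w}(E/2)=0$ for $w\le q-d$.
\end{lemma}
\begin{proof}
First take $E=\HZ\wedge S^{q,q}\wedge U_+$ with $U$ smooth and projective of pure dimension $e$.
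By duality the comparison map on $\pi_{s,w}(E/2)$ is
\[
H^{2e+q-s,\,e+q-w}(U)\to H^{2e+q-s}_{\et}(U;\Z/2).
\]
It is an isomorphism because $e+q-w\ge e+d$.
Both sides commute with sums in $E$.
By resolution of singularities the claim therefore holds for $\HZ\wedge E'$ whenever $E'$ is $q$-effective.
By the bar resolution it holds for every $\HZ$-module whose underlying spectrum is $q$-effective.

For general $E$ this applies to the slices, by (E2), and hence to each $E/f_jE$.
We may pass to the limit over $j$.
On the motivic side this is (E3).
On the \'etale side it follows from \eqref{eq:etconn}, since $f_jE\in\cC(n,j)$.
\end{proof}

\begin{lemma}\label{lem:range}
If $d\le2$ and $w\ge0$, then $D_{s,w}(\Sph/2)=0$ for $s>2w$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:QL} we may replace $\Sph$ by $\Sph/f_{w+2}\Sph$.
By (E2), this quotient mod $2$ is a finite extension of spectra $\Sigma^{m,t}\HZ/2$ with $t\le w+1$ and $m\le2t$.
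The map $H^{i,j}(k)\to H^i_{\et}(k;\Z/2)$ is always injective, and it is bijective for $i\le j$.
So $D_{s,w}(\Sigma^{m,t}\HZ/2)$ can be nonzero only if $m-s>t-w$.
In that case $s<t+w\le 2w+1$.
\end{proof}

\section{A detour to $S^1$-spectra}\label{sec:detour}
We now prove a suspension theorem which restricts the weight but not the stem.
As before $k\subset\C$ and $d=\cd_2(k)<\infty$.
For $E\in\SHS(k)$ put
\[
G(E)=\fib(E\to\omega^\infty\sigma^\infty E).
\]
Recall that $\omega^\infty\sigma^\infty E=\colim_j\Omega^{2j,j}\Sigma^{2j,j}E$.
In particular $G$ preserves colimits and commutes with extension of the base field.

\begin{lemma}\label{lem:freud}
If $E\in\cC(n,q)$ with $q\ge2$, then $G(E)\in\cC(n+q-1,2q)$.
\end{lemma}
\begin{proof}
We first prove the same estimate for $G_1(E)=\fib(E\to\Omega^{2,1}\Sigma^{2,1}E)$.
This functor is exact and preserves colimits.
So we may take $n=0$ and $E=\Sigma^\infty_{S^1}Y$ with $Y=S^{q,q}\wedge U_+$.

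Let $\Phi_m$ be the fiber of $\Sigma^mY\to\Omega^{2,1}\Sigma^{2,1}\Sigma^mY$ in motivic spaces.
The $\Phi_m$ form a prespectrum.
Spectrification commutes with fibers and with $\Omega^{2,1}$, so $G_1(E)\simeq\colim_m\Sigma^{-m}\Sigma^\infty_{S^1}\Phi_m$.
For $m\ge q$, (M4) with $p=m+q$ gives $\Phi_m\in O(S^{m+3q-1,2q})$.
Hence $G_1(E)\in\cC(q-1,2q)$.

Now let $E\in\cC(n,q)$ be arbitrary.
The fiber of the $j$-th map in the colimit defining $\omega^\infty\sigma^\infty E$ is $\Omega^{2j,j}G_1(\Sigma^{2j,j}E)$.
By the first part and (E1), it lies in $\cC(n+q+j-1,2q+j)$, which is contained in $\cC(n+q-1,2q)$.
The spectrum $G(E)$ is a colimit of extensions of these fibers.
\end{proof}

\begin{lemma}\label{lem:acyclic}
If $E\in\cC(n,q)$ with $q\ge0$, then $L(\sigma^\infty G(E)/2)=0$.
\end{lemma}
\begin{proof}
It suffices to check the stalk.
So we may take $k=\C$ and show that $\Be(G(E)/2)=0$.

Put $E'=\sigma^\infty E/2$ and $N=\omega^\infty E'$.
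By (E4), the map from the constant presheaf with value $N(\C)$ to $N$ is an equivalence on henselizations at closed points.
It is therefore an \'etale local equivalence, and it induces an equivalence $N(\C)\to\Be(N)$.
The composite with the counit $\Be(N)\to\Be(E')$ is the comparison map in weight zero.
This composite is an equivalence by Lemma~\ref{lem:QL} with $d=0$.
So the counit is an equivalence after realization.
The same then holds for its section, the unit $E/2\to N$.
\end{proof}

\begin{theorem}\label{thm:susp}
Let $E\in\SHS(k)$ lie in $\cC(n,q)$ with $q\ge2$.
Then
\[
\pi_{s,w}(E/2)\to\pi_{s,w}(\sigma^\infty E/2)
\]
is an isomorphism for $0\le w\le 2q-d$ and all $s$.
If $E$ is killed by a power of $2$, the same holds with $E$ in place of $E/2$.
\end{theorem}
\begin{proof}
Put $E_0=E$ and $E_{i+1}=G(E_i)$.
By Lemma~\ref{lem:freud} we have $E_i\in\cC(n+i,2q)$ for $i\ge1$.
Lemmas~\ref{lem:QL} and \ref{lem:acyclic} then give
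\[
\pi_{*,w}(\omega^\infty\sigma^\infty E_i/2)=\pi_{*,w}(\sigma^\infty E_i/2)=0\qquad(i\ge1,\ 0\le w\le2q-d).
\]
Hence $\pi_{s,w}(E_1/2)\cong\pi_{s,w}(E_i/2)$ for all $i\ge1$.
The right side vanishes once $n+i>s-w$.
This proves the first claim.

It also shows that $2$ acts invertibly on $\pi_{*,w}(E_1)$.
If $E$ is killed by a power of $2$ then so is $E_1$, and these groups are zero.
\end{proof}

\section{Projective spaces and the transfer}\label{sec:proj}
The purpose of this section is to construct a motivic form of $\RP^\infty$ with cells of weight between $1$ and $b$, and a transfer defined on it after $b$ Tate suspensions.
Fix $b\ge1$ and a field $k\subset\C$.

Let $W$ be a smooth quasi-projective scheme with a free action of the group $C_2$ of order two.
For $0\le r\le\infty$ give the simplicial sphere $S^{r-1}$ the antipodal action, and let $P(W,r)$ be the homotopy pushout of
\begin{equation}\label{eq:pushout}
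W/C_2\longleftarrow (W\times S^{r-1})_{hC_2}\longrightarrow\RP^{r-1}.
\end{equation}
Here the homotopy orbits are the ordinary ones, and $\RP^{r-1}$ is a constant motivic space.
Attaching the top cell of $\RP^{r-1}$ gives
\begin{equation}\label{eq:quot}
P(W,r)/P(W,r-1)\simeq\Sigma^{r-1}\cofib(W_+\to S^0)\qquad(1\le r<\infty).
\end{equation}

Take $W=\A^b\setminus0$ with the sign action.
For $2b-1\le m\le\infty$ define
\[
\bP_m=\fib\bigl(\Sigma^\infty_{S^1}P(W,m-2b+1)_+\to\Sph\bigr)\in\SHS(k).
\]
The Betti realization of $P(W,r)$ is the quotient of the join $S^{2b-1}*S^{r-1}$ by the antipodal map.
So $\Be(\bP_m)\simeq\Sigma^\infty\RP^m$.
In particular the map $BC_2\to P(W,\infty)$ is an equivalence after realization.

\begin{lemma}\label{lem:cells}
The $\bP_m$ extend to a filtration $0=\bP_0\to\bP_1\to\bP_2\to\cdots$ with
\[
\bP_m/\bP_{m-1}\simeq S^{m,w(m)},\qquad w(m)=\min(\lceil m/2\rceil,b).
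\]
\end{lemma}
\begin{proof}
For $m\ge2b$ this is \eqref{eq:quot}.
For $j\le b$ let $B_j=(\A^j\setminus0)/C_2$, and let $\bP_{2j-1}$ be its reduced suspension spectrum.
We have $B_1\cong\Gm$.

The image of the last coordinate axis in $B_{j+1}$ is a copy of $\Gm$ with trivial normal bundle.
Its complement is a line bundle over $B_j$.
By homotopy purity
\[
\bP_{2j+1}/\bP_{2j-1}\simeq T^j\wedge(\Gm)_+\simeq S^{2j,j}\vee S^{2j+1,j+1}.
\]
Define $\bP_{2j}$ as the preimage of the first summand.
\end{proof}

\begin{lemma}\label{lem:torsion}
Suppose $k$ is not formally real and $m$ is even.
Then $T^b\wedge\bP_m$ lies in $\cC(0,b+1)$ and is killed by a power of $2$.
\end{lemma}
\begin{proof}
The first claim holds because $1\le w(i)\le i$ for every cell.

Since $w(2j-1)=w(2j)$, the spectrum $T^b\wedge\bP_{2j}/\bP_{2j-2}$ is the cone on a self-map $u$ of a sphere.
By (M1), $u$ is an element of $GW(k)$.
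The filtration realizes to a cell structure on $\Sigma^\infty\RP^\infty$ with one cell in each positive dimension, so $u$ has rank $\pm2$.
Then $u\mp2$ is nilpotent, and $u$ divides some $2^N$.
Its cone is therefore killed by $2^{2N}$.
Finally, $T^b\wedge\bP_m$ is a finite extension of these cones.
\end{proof}

\begin{lemma}\label{lem:transfer}
There is a map $\lambda:T^b\wedge\bP_\infty\to T^b$ in $\SHS(k)$ whose Betti realization is the $2b$-fold suspension of the reduced transfer $\Sigma^\infty\RP^\infty\to\Sph$.
\end{lemma}
\begin{proof}
Let $V$ be smooth, and let $Z\subset V\times\A^b$ be closed and finite \'etale over $V$.
The normal bundle of $Z$ is pulled back from the tangent bundle of $\A^b$, and is thereby trivialized.
Homotopy purity gives a collapse map
\[
c_Z:V_+\wedge\PP^b/\PP^{b-1}\to (V\times\PP^b)/(V\times\PP^b\setminus Z)\simeq Z_+\wedge T^b ,
\]
which is natural for base change in $V$.
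We use the collapse onto the origin to identify $\PP^b/\PP^{b-1}$ with $T^b$.

Let $Z=\{(v,\pm v)\}\subset W\times\A^b$.
It is invariant under $C_2$ acting on the first factor only, and this action interchanges its two components.
So $Z$ descends to $W/C_2$.
The collapse followed by the projection to $T^b$ defines
\[
t_1:(W/C_2)_+\wedge T^b\to T^b .
\]
By naturality, the restriction of $t_1$ to $W_{hC_2}$ is obtained by taking homotopy orbits of the equivariant map
\[
c:W_+\wedge T^b\xrightarrow{\ c_Z\ }Z_+\wedge T^b\to (C_2)_+\wedge T^b ,
\]
where the second map records the component of $Z$.

In $\SHS(k)$ the target of $c$ is coinduced.
So the equivariant homotopy class of $c$ is determined by the underlying homotopy class of its projection to one summand.
This projection is the collapse onto the graph $\{(v,v)\}$.
The graphs $\{(v,sv)\}$ for $s\in\A^1$ give a homotopy from it to the projection $W_+\wedge T^b\to T^b$.
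Hence $c$ is equivariantly homotopic to this projection followed by the diagonal $T^b\to (C_2)_+\wedge T^b$.

On homotopy orbits the diagonal induces the classical transfer $t_2:(BC_2)_+\wedge T^b\to T^b$.
We have shown that $t_1$ and $t_2$ agree on $W_{hC_2}$.
By \eqref{eq:pushout} with $r=\infty$, they glue to a map $P(W,\infty)_+\wedge T^b\to T^b$.
Let $\lambda$ be its restriction to $T^b\wedge\bP_\infty$.
Its realization can be computed on $BC_2$, where it is given by $t_2$.
\end{proof}

\section{Splitting off the top cell}\label{sec:split}
We show here that the top cell of $T^b\wedge\bP_a$ splits off in the following three situations.
\begin{center}
\small
\begin{tabular}{l|l|l}
$(a,b)$ & $R$ & $k$\\ \hline
$(3,1)$ & $\Z[1/2,\zeta_8]$ & $\Q(\zeta_8)$\\
$(7,1)$, $(7,3)$ & $\Z[1/2,\zeta_{16}]$ & $\Q(\zeta_{16})$\\
$(7,2)$ & $\Z[1/2,\sqrt2]$ & any totally imaginary number field containing $\sqrt2$
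\end{tabular}
\end{center}
In each case $2b<a$ and $\cd_2(k)=2$.
On $\pi_1^{\et}(R)$ we have $\chi^b\equiv1$ modulo $8$ if $a=3$, and modulo $16$ if $a=7$.
Let $\phi:S^{a-1,b}\to\bP_{a-1}$ be the attaching map of the top cell of $\bP_a$ over $k$.

\begin{lemma}\label{lem:H2}
Let $A$ be a locally constant sheaf of finite abelian $2$-groups on $R$ whose monodromy group is a $2$-group.
Then the restriction $H^2_{\et}(R;A)\to\bigoplus_{v\text{ real}}H^2_{\et}(\R;A)$ is injective.
\end{lemma}
\begin{proof}
The fraction field of $R$ has class number one and a single prime above $2$.
So $\operatorname{Pic}(R)=0$ and $\operatorname{Br}(R)\cong\bigoplus_{v\text{ real}}\Z/2$.
The Kummer sequence gives the claim for $A=\Z/2$.
Restriction to the real places is also surjective on $H^1_{\et}(-;\Z/2)$, because the units $-1$ and $1+\sqrt2$ generate all signatures.

A general $A\ne0$ has a quotient $\Z/2$.
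The claim follows by induction on the order of $A$ and the four lemma.
\end{proof}

\begin{lemma}\label{lem:etsplit}
The \'etale realization $L(\sigma^\infty\phi)$ is null over $k$.
\end{lemma}
\begin{proof}
\emph{Step 1: a model over $R$.}
For odd $b$ we use $W=\A^b\setminus0$ over $R$.
For $b=2$ we use instead the quadric $W=\{y_1^2+\dots+y_4^2=1\}$ with the sign action.
The quaternion algebra $(-1,-1)$ over $\Q(\sqrt2)$ ramifies only at the real places, so it splits over $k$.
Hence $W_k\cong SL_2$.
The first column $SL_2\to\A^2\setminus0$ is an equivariant affine bundle, and it induces an affine bundle on the quotients by $C_2$.
So in all cases \eqref{eq:pushout} defines spectra $\bP_{a-1}\to\bP_a\to\bP_\infty$ over $R$ which pull back to the given ones over $k$.

Put $S=\bP_a/\bP_{a-1}$.
Then $LS$ is invertible, with stalk $S^a$ and monodromy $\chi^b$.
For $b=2$ the last assertion holds on every totally imaginary quadratic extension of $\Q(\sqrt2)$.
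The Galois groups of these extensions generate that of $\Q(\sqrt2)$, so it holds over $R$.

\emph{Step 2: the sheaf of splittings.}
Let $\mathcal N$ be the \'etale sheaf of spaces of sections of $L\bP_a\to LS$.
We must show that $\mathcal N(k)$ is nonempty.
The manifold $\RP^a$ is parallelizable, so its top cell splits off stably and $\mathcal N$ has nonempty stalks.
Thus $\mathcal N$ is a torsor under $\Omega^\infty\mathcal F$, where $\mathcal F=\underline{\operatorname{Hom}}(LS,L\bP_{a-1})$.

Each of $W$ and $W/C_2$ is either built from spheres as in Lemma~\ref{lem:cells}, or is the complement of a smooth quadric in a smooth projective $R$-scheme.
So the mod $2$ homology sheaves of $\mathcal F$ are locally constant.
Since $a-1$ is even, the stable homotopy groups of $\RP^{a-1}$ are finite $2$-groups.
By the Hurewicz theorem the sheaves $\pi_i\mathcal F$ are then finite and locally constant.
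The mod $2$ homology groups of the stalk have dimension at most one, so the monodromy acts trivially on them and on the Adams spectral sequence.
It therefore acts on each $\pi_i\mathcal F$ through a $2$-group.

\emph{Step 3: an invariant component.}
The stalk of $\pi_0\mathcal N$ is the set of classes $x\in\pi^s_a(\RP^a)\otimes\Z_2$ of degree one on the top cell.
The kernel of $\pi^s_a(\RP^a)\to\pi^s_a(\RP^\infty)$ is generated by the double covering, which has degree $2$.
So such an $x$ is determined by its image $\bar x\in\pi^s_a(\RP^\infty)$.

The Galois action on the stalk of $L\bP_\infty$ is trivial, since that stalk comes from the constant space $BC_2$.
Hence an element $\gamma$ of the Galois group sends $\bar x$ to $\chi(\gamma)^{-b}\bar x$.
By \cite{Liu},
\[
\pi^s_3(\RP^\infty)\cong\Z/8,\qquad \pi^s_7(\RP^\infty)\cong\Z/16\oplus\Z/2 .
\]
Our congruence for $\chi^b$ shows that $x$ is fixed.
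It defines a section of $\pi_0\mathcal N$ over $R$.

\emph{Step 4: lifting the component.}
The obstruction to lifting $x$ to the $1$-truncation of $\mathcal N$ is a class $o\in H^2_{\et}(R;\pi_1\mathcal F)$.
Real places occur only for $b=2$.
There the inclusion $S^3=W(\R)\subset W(\C)$ is an equivalence, and it commutes with the sign action and with conjugation.
So at a real place $L\bP_a\to LS$ is a map of constant sheaves.
Then $\mathcal N$ is constant there, and $o$ restricts to zero.
By Lemma~\ref{lem:H2} we get $o=0$.

Now restrict to $k$.
The remaining obstructions lie in the groups $H^{i+1}_{\et}(k;\pi_i\mathcal F)$ with $i\ge2$.
These vanish, and the Postnikov tower converges, because $\cd_2(k)=2$.
\end{proof}

\begin{proposition}\label{prop:split}
The map $T^b\wedge\phi$ is null in $\SHS(k)$.
\end{proposition}
\begin{proof}
We first show that $\sigma^\infty\phi=0$.
Every cell $S^{m,w(m)}$ of $\bP_{a-1}$ satisfies $m-2w(m)<a-2b$.
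Indeed, the left side is at most $0$ for $m\le 2b$, and it equals $m-2b$ otherwise.
So Lemma~\ref{lem:range} gives
\[
D_{a,b}(S^{m,w(m)}/2)=D_{a-m,\,b-w(m)}(\Sph/2)=0 .
\]
It follows that $D_{a,b}(\sigma^\infty\bP_{a-1}/2)=0$, and so $D_{a,b}(\sigma^\infty\bP_{a-1})$ is $2$-divisible.
By Lemma~\ref{lem:torsion} this group is killed by a power of $2$, hence it is zero.
Therefore $\pi_{a-1,b}(\sigma^\infty\bP_{a-1})$ injects into its \'etale counterpart.
Lemma~\ref{lem:etsplit} now gives $\sigma^\infty\phi=0$.

The map $T^b\wedge\phi$ is an element of $\pi_{a-1+2b,\,2b}(T^b\wedge\bP_{a-1})$.
By Lemma~\ref{lem:torsion}, Theorem~\ref{thm:susp} applies to its target with $q=b+1$ and $d=2$.
Since $2b=2q-d$, this group injects into the corresponding group in $\SH(k)$.
There the element vanishes.
\end{proof}

\section{Multiplications on motivic spheres}\label{sec:main}
It remains to pass from an $S^1$-stable Hopf element to a multiplication, and to collect the results.

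\begin{lemma}\label{lem:james}
Let $k\subset\C$ be a field which is not formally real.
Let $Y=S^{a,b}$ with $a$ odd, $b\ge1$ and $n=a-b\ge2$.
Suppose there is a map $S^{2a+1,2b}\to S^{a+1,b}$ in $\SHS(k)$ whose Betti realization is detected by $\Sq^{a+1}$.
Then there is a map $g:Y\wedge Y\to J_2Y$ whose composite with $J_2Y\to J_2Y/Y=Y\wedge Y$ is an equivalence, and $Y$ is an $H$-space.
\end{lemma}
\begin{proof}
The space $\Sigma Y$ is $n$-connected, and the source of the given map is $S^{2n+1}\wedge\Gm^{\wedge2b}$.
By (M2) the map comes from a map of spaces $\Sigma Y\wedge Y\to\Sigma Y$, whose realization has odd Hopf invariant.
The realization of the Whitehead square of $\Sigma Y$ has Hopf invariant $\pm2$, because $a+1$ is even.
Adding a multiple of it, we obtain a map $f$ whose realization has Hopf invariant $1$.

Since $2n\le3n-2$, (M3) shows that the adjoint of $f$ lifts to a map $g:Y\wedge Y\to J_2Y$.
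Its composite with the collapse onto $Y\wedge Y$ is an element of $GW(k)$.
The rank of this element is the James-Hopf invariant of $\Be(f)$, which is $\pm1$.
By (M1) it is a unit.

The map $Y\vee(Y\wedge Y)\to J_2Y$ given by the inclusion and $g$ therefore has contractible cofiber.
It is an equivalence by (M3).
So $Y$ is a retract of $J_2Y$.
Since $J_2Y$ is the pushout of $Y\times Y\leftarrow Y\vee Y\to Y$, a retraction gives a unital multiplication.
\end{proof}

\begin{theorem}\label{thm:main}
Let $F$ be a field of characteristic zero.
\begin{enumerate}
\item The spheres $S^{0,0}$, $S^{1,0}$, $S^{3,0}$, $S^{7,0}$, $S^{1,1}$, $S^{3,2}$ and $S^{7,4}$ are $H$-spaces over $F$.
\item $S^{3,1}$ is an $H$-space if and only if $\zeta_8\in F$.
\item Each of $S^{7,1}$ and $S^{7,3}$ is an $H$-space if and only if $\zeta_{16}\in F$.
\item If $S^{7,2}$ is an $H$-space, then $\sqrt2\in F$ and $-1$ is a sum of two squares in $F$.
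If $F$ contains $\sqrt2$ and a totally imaginary number field, then $S^{7,2}$ is an $H$-space.
\item No other sphere $S^{a,b}$ is an $H$-space.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) was recalled in the introduction.
Part (5) and the necessary conditions are Proposition~\ref{prop:nec}.

Base change preserves spheres and products.
So it suffices to construct the multiplications over the fields $k$ of Section~\ref{sec:split}.
By Proposition~\ref{prop:split} there is a map
\[
y:S^{a+2b,2b}\to T^b\wedge\bP_a
\]
in $\SHS(k)$ of degree one on the top cell.
Compose it with the transfer $\lambda$ of Lemma~\ref{lem:transfer}.
In the cone of the reduced transfer $\Sigma^\infty\RP^\infty\to\Sph$, every $\Sq^{m+1}$ with $m\ge1$ is nonzero on the bottom class \cite{KP}.
As $\Be(y)$ is nonzero in mod $2$ homology, $\Be(\lambda y)$ is detected by $\Sq^{a+1}$.

The $(a+1-2b)$-fold simplicial suspension of $\lambda y$ is a map $S^{2a+1,2b}\to S^{a+1,b}$.
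In all four cases $a-b\ge2$, so Lemma~\ref{lem:james} applies.
\end{proof}

\begin{corollary}
Over a field of characteristic zero containing $\zeta_{16}$, and in particular over $\C$, the sphere $S^{a,b}$ is an $H$-space if and only if $a\in\{0,1,3,7\}$ and $2b\le a+1$.
Over a formally real field only the seven classical spheres are $H$-spaces.
\end{corollary}
\begin{proof}
A field containing $\zeta_{16}$ contains $\sqrt2$ and $\Q(\sqrt{-1})$.
In a formally real field $-1$ is not a sum of squares, so none of the necessary conditions in (2), (3) and (4) holds.
\end{proof}

\begin{remark}
For $F=\Q(\sqrt2)(x,y)$ with $x^2+y^2=-1$, the proof of Lemma~\ref{lem:etsplit} removes the obstruction in $H^2$.
But $\cd_2(F)=3$, and Theorem~\ref{thm:susp} falls one weight short.
This is the main reason for the gap in part (4).
\end{remark}

\section{Hopf elements and homotopy sheaves}\label{sec:app}
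We close with two consequences.
The first says that the stable and unstable problems have the same answer in the four new bidegrees.

\begin{corollary}
Let $F\subset\C$.
There is a Hopf element in $\pi_{3,1}(\Sph)$ if and only if $\zeta_8\in F$.
There is one in $\pi_{7,1}(\Sph)$, or in $\pi_{7,3}(\Sph)$, if and only if $\zeta_{16}\in F$.
If $F$ contains a totally imaginary number field, there is one in $\pi_{7,2}(\Sph)$ if and only if $\sqrt2\in F$.
\end{corollary}
\begin{proof}
Necessity is Lemma~\ref{lem:galois}.
For sufficiency, stabilize the map $\lambda y$ in the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
Let $(a,b)$ and $k$ be as in Section~\ref{sec:split}, and put $n=a-b$.
Over any extension of $k$, the Milnor-Witt $K$-theory sheaf $\mathbf K^{MW}_{2b}$ is a direct summand of $\pi^{\A^1}_{2n+1}(S^{a+1,b})$.
For example, $\mathbf K^{MW}_2$ is a summand of $\pi_5^{\A^1}(\Sigma^2\PP^1)$ when the field contains $\zeta_8$.
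\end{corollary}
\begin{proof}
Let $Y=S^{a,b}$.
The James-Hopf map $JY\to J(Y\wedge Y)$ extends the collapse $J_2Y\to Y\wedge Y$ \cite{AWW}.
Its composite with the map $g$ of Lemma~\ref{lem:james} is therefore the inclusion $Y\wedge Y\to J(Y\wedge Y)$, up to an automorphism of $Y\wedge Y$.
By \cite[Corollary 6.43]{Morel} this inclusion induces an isomorphism on $\pi^{\A^1}_{2n}$, and both sheaves are $\mathbf K^{MW}_{2b}$.
So $g$ induces a split injection of $\mathbf K^{MW}_{2b}$ into $\pi^{\A^1}_{2n}(JY)=\pi^{\A^1}_{2n+1}(\Sigma Y)$.
\end{proof}

\begin{thebibliography}{AWW17}
\footnotesize
\bibitem[Ada60]{Adams} J. F. Adams, \emph{On the non-existence of elements of Hopf invariant one}, Ann. of Math. 72 (1960).
\bibitem[AD18]{AD} A. Ananyevskiy and A. Druzhinin, \emph{Rigidity for linear framed presheaves and generalized motivic cohomology theories}, Adv. Math. 333 (2018).
\bibitem[ABH23]{ABH} A. Asok, T. Bachmann and M. J. Hopkins, \emph{On $\PP^1$-stabilization in unstable motivic homotopy theory}, arXiv:2306.04631.
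\bibitem[ADF17]{ADF} A. Asok, B. Doran and J. Fasel, \emph{Smooth models of motivic spheres and the clutching construction}, Int. Math. Res. Not. (2017).
\bibitem[AWW17]{AWW} A. Asok, K. Wickelgren and B. Williams, \emph{The simplicial suspension sequence in $\A^1$-homotopy}, Geom. Topol. 21 (2017).
\bibitem[Bac17]{Bac17} T. Bachmann, \emph{The generalized slices of Hermitian $K$-theory}, J. Topol. 10 (2017).
\bibitem[Bac21]{Bac21} T. Bachmann, \emph{Rigidity in \'etale motivic stable homotopy theory}, Algebr. Geom. Topol. 21 (2021).
\bibitem[BE{\O}20]{BEO} T. Bachmann, E. Elmanto and P. A. {\O}stv{\ae}r, \emph{Stable motivic invariants are eventually \'etale local}, arXiv:2003.04006.
\bibitem[BH21]{BH} T. Bachmann and M. Hoyois, \emph{Remarks on \'etale motivic stable homotopy theory}, arXiv:2104.06002.
\bibitem[B{\O}21]{BO} T. Bachmann and P. A. {\O}stv{\ae}r, \emph{Topological models for stable motivic invariants of regular number rings}, arXiv:2102.01618.
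\bibitem[BY20]{BY} T. Bachmann and M. Yakerson, \emph{Towards conservativity of $\Gm$-stabilization}, Geom. Topol. 24 (2020).
\bibitem[BCQ25]{BCQ} W. Balderrama, D. L. Culver and J. D. Quigley, \emph{The motivic lambda algebra and motivic Hopf invariant one problem}, Geom. Topol. 29 (2025).
\bibitem[DI04]{DI04} D. Dugger and D. C. Isaksen, \emph{Topological hypercovers and $\A^1$-realizations}, Math. Z. 246 (2004).
\bibitem[DI13]{DI13} D. Dugger and D. C. Isaksen, \emph{Motivic Hopf elements and relations}, New York J. Math. 19 (2013).
\bibitem[DF94]{DF} W. G. Dwyer and E. M. Friedlander, \emph{Topological models for arithmetic}, Topology 33 (1994).
\bibitem[GW25]{GW} S. Gant and B. Williams, \emph{Motivic homotopy groups of spheres and free summands of stably free modules}, preprint, 2025.
\bibitem[HY07]{HY} J. Hornbostel and S. Yagunov, \emph{Rigidity for Henselian local rings and $\A^1$-representable theories}, Math. Z. 255 (2007).
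\bibitem[KP72]{KP} D. S. Kahn and S. B. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. 78 (1972).
\bibitem[KW19]{KW} J. I. Kylling and G. M. Wilson, \emph{Strong convergence in the motivic Adams spectral sequence}, arXiv preprint, 2019.
\bibitem[Lev08]{Lev08} M. Levine, \emph{The homotopy coniveau tower}, J. Topol. 1 (2008).
\bibitem[Lev14]{Lev14} M. Levine, \emph{A comparison of motivic and classical stable homotopy theories}, J. Topol. 7 (2014).
\bibitem[Liu63]{Liu} A. Liulevicius, \emph{A theorem in homological algebra and stable homotopy of projective spaces}, Trans. Amer. Math. Soc. 109 (1963).
\bibitem[Mor12]{Morel} F. Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in Math. 2052, Springer, 2012.
\bibitem[Rio12]{Riou} J. Riou, \emph{Op\'erations de Steenrod motiviques}, arXiv:1207.3121.
\bibitem[RS{\O}19]{RSO} O. R\"ondigs, M. Spitzweck and P. A. {\O}stv{\ae}r, \emph{The first stable homotopy groups of motivic spheres}, Ann. of Math. 189 (2019).
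\bibitem[Voe03a]{V03a} V. Voevodsky, \emph{Reduced power operations in motivic cohomology}, Publ. Math. IH\'ES 98 (2003).
\bibitem[Voe03b]{V03b} V. Voevodsky, \emph{Motivic cohomology with $\Z/2$-coefficients}, Publ. Math. IH\'ES 98 (2003).
\bibitem[WW19]{WW} K. Wickelgren and B. Williams, \emph{The simplicial EHP sequence in $\A^1$-algebraic topology}, Geom. Topol. 23 (2019).
\end{thebibliography}

\end{document}
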